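# Polynomial cohomology of arithmetic groups

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\Gamma$ be an arithmetic subgroup of a connected semisimple $\mathbb Q$-group $\mathbf G$ of positive $\mathbb Q$-rank. Write $D=G/K$ for the symmetric space of $G=\mathbf G(\mathbb R)$, $r$ for its rank, $o$ for its base point, and $X=\Gamma\backslash D$. Give $D$ the metric defined by a positive multiple of the Killing form. All cohomology has complex coefficients.

A homogeneous cochain $c(\gamma_0,\dots,\gamma_k)$ on $\Gamma$ is *polynomial* if it is bounded by a polynomial in the word diameter of $\{\gamma_0,\dots,\gamma_k\}$. These cochains form a complex, whose cohomology is denoted $H^*_{\rm pol}(\Gamma)$. There is a *comparison map*
$$H^*_{\rm pol}(\Gamma)\longrightarrow H^*(\Gamma).$$
Its surjectivity is one of the two hypotheses in the work of Connes and Moscovici on the Novikov conjecture [8]. It fails for certain solvable groups [11].

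The comparison map is an isomorphism for uniform lattices [17], [20] and for lattices of rank one [12]. For irreducible non-uniform lattices of higher rank, Bader and Sauer [3, Cor. 6.16] proved that it is an isomorphism in degrees less than $r$. This is a key step in their theorem on higher property (T); see also [4], [15]. Their proof uses the polynomial filling inequalities of Leuzinger and Young [14], which are false in dimension $r$. We know of no computation of $H^*_{\rm pol}(\Gamma)$, or of its image, from that degree on.

We compute both in every degree. Let $\overline X$ be the reductive Borel–Serre compactification of $X$ (1.3).

THEOREM A. *Suppose that $\mathbf G$ is almost $\mathbb Q$-simple and $r\ge2$. There is an isomorphism of graded algebras*
$$H^*_{\rm pol}(\Gamma)\simeq H^*(\overline X)$$
*under which the comparison map becomes restriction from $\overline X$ to $X$.*

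By Margulis's arithmeticity theorem, these groups are, up to commensurability and finite kernels, all the irreducible non-uniform lattices of higher rank.

COROLLARY A. *Under the same hypotheses, the following are equivalent for $\xi\in H^k(\Gamma)$:*

1. *$\xi$ is represented by a cocycle of subexponential growth;*
2. *$\xi$ is represented by a polynomial cocycle of degree at most $\min(k,r)$;*
3. *$\xi$ is represented by a bounded closed form on $X$;*
4. *$\xi$ extends to $\overline X$.*

The remaining classes grow exponentially, and their rates can be found. For $\sigma=(\gamma_0,\dots,\gamma_k)$, let $R(\sigma)$ be the radius of the smallest ball in $D$ containing all the points $\gamma_io$. For $\beta\ge0$, let $C^\bullet_\beta(\Gamma)$ be the complex of $\Gamma$-invariant cochains such that
$$|c(\sigma)|\le C\,(1+R(\sigma))^m e^{\beta R(\sigma)}$$
for some $C$ and $m$. Let $H^*_\beta(\Gamma)$ be its cohomology.

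Let $\mathbf P$ be a rational parabolic subgroup, with nilradical $\mathfrak n_P$, split component $\mathfrak a_P$ and positive chamber $\mathfrak a_P^+$. For $\mu\in\mathfrak a_P^*$ put
$$\|\mu\|_P=\max\{\mu(H): H\in\overline{\mathfrak a_P^+},\ \|H\|\le1\}.$$
Let $H^*(\mathfrak n_P)_{\le\beta}$ be the sum of the subspaces of $H^*(\mathfrak n_P)$ of weight $-\mu$ with $\|\mu\|_P\le\beta$. Let $\Sigma_k$ be the finite set of all numbers $\|\mu\|_P$ such that $-\mu$ is a weight of $H^q(\mathfrak n_P)$ for some $\mathbf P$ and some $q\le k$. Kostant's theorem [13] lists these weights. Write $\rho_0$ for the half-sum of the roots in the nilradical of a minimal $\mathbf P$.

THEOREM B. (i) *If $\Gamma$ is neat, $H^*_\beta(\Gamma)$ is the hypercohomology of a complex of sheaves on $\overline X$ whose stalk cohomology along the $\mathbf P$-stratum is $H^*(\mathfrak n_P)_{\le\beta}$.*

(ii) *For any $\Gamma$ and any $\xi\in H^k(\Gamma)$, there is a least $\beta=\beta(\xi)$ such that $\xi$ comes from $H^k_\beta(\Gamma)$. It belongs to $\Sigma_k$, and $\beta(\xi)\le2\|\rho_0\|$.*

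We call $\beta(\xi)$ the *growth exponent* of $\xi$. The upper bound is optimal for every $\mathbf G$:

THEOREM C. (i) *Every $\Gamma$ has a subgroup of finite index carrying a class of exponent $2\|\rho_0\|$.*

(ii) *Let $\mathbf G=\mathrm{SL}(n)$, $n\ge3$, with $\|\mathrm{diag}(h_i)\|^2=\sum h_i^2$. Every class of degree $k$ has exponent at most $\sqrt{k(k+1)}$. Equality holds for a class of degree $n-1$ on $\mathrm{SL}(n,\mathbb Z)$ if $n$ is even, and on the principal congruence subgroup of level $3$ if $n$ is odd.*

The proof of Theorems A and B has two steps. The first (§2) replaces cochains by differential forms whose growth is measured by the depth in the cusps. It uses a Weil double complex, and the main point is a partition of unity that remains controlled in the thin part of $X$. The second (§3) is a local calculation on $\overline X$.

That calculation has close predecessors. Zucker showed that the $L^p$ cohomology of $X$ is $H^*(\overline X)$ for large finite $p$ [23]. Nair [18] identified Franke's logarithmically weighted $L^2$ cohomology [9] with the weighted cohomology of Goresky, Harder and MacPherson [10]. We use their scheme of averaging over the unipotent radical and then integrating along the split component. The factor $(1+R)^m$ does the work of the logarithms in [9] and [18]. We work with supremum norms and with weights that are not characters, so we give the calculation in full.

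Section 0 treats $\mathrm{SL}(2)$ as an illustration. Theorem C is proved in §4, and §5 records some consequences.

## 0. Example: $\mathbf G=\mathrm{SL}(2)$

Let $D$ be the upper half-plane, of curvature $-1$, and let $\Gamma$ be neat. The space $\overline X$ adds one point for each cusp. Near a cusp the depth is $t=\log y$, up to a bounded error, and $|dx|=e^t$.

After averaging over $x$, a form can be written $\eta_0+dx\wedge\eta_1$, where $\eta_0,\eta_1$ are forms on a half-line. The growth condition is
$$|\eta_0|\le C(1+t)^me^{\beta t},\qquad |\eta_1|\le C(1+t)^me^{(\beta-1)t}.$$
When the exponent is nonnegative, we integrate from a finite point, and only the constants survive in cohomology. When it is negative, we integrate from infinity, and nothing survives. The factor $(1+t)^m$ is needed when the exponent is zero.

Thus $H^*_\beta(\Gamma)$ is $H^*(\overline X)$ for $\beta<1$ and $H^*(X)$ for $\beta\ge1$. The threshold can be seen directly. If $u$ is unipotent and nontrivial, then $R(1,u^j)=\log j+O(1)$. So a homomorphism that is nonzero on $u$ grows at least like $e^R$.

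## 1. Preliminaries

1.1. *Notation.* For a rational parabolic subgroup $\mathbf P$, let $P=NA_PM_P$ be the Langlands decomposition determined by $K$, and put $\mathfrak n=\mathfrak n_P$. Let $\Delta_P$ be the set of simple roots of $\mathfrak a_P$ in $\mathfrak n$, and $2\rho_P$ the sum of all roots in $\mathfrak n$, with multiplicity. Put $D_P=M_P/(K\cap M_P)$, $\Gamma_P=\Gamma\cap P$ and $\Gamma_N=\Gamma\cap N$.

The Chevalley–Eilenberg complex is a direct sum of subcomplexes
$$\Lambda^\bullet\mathfrak n^*=\bigoplus_\mu\Lambda^\bullet_\mu ,$$
where $\mathfrak a_P$ acts on $\Lambda^\bullet_\mu$ by $-\mu$. Both $\mu$ and $2\rho_P-\mu$ are sums of roots in $\mathfrak n$. Hence
$$\|\mu\|_P\le2\|\rho_P\|\le2\|\rho_0\|,\qquad \|\mu\|_P=0\iff\mu=0,\qquad \Lambda^\bullet_0=\mathbb C. \tag{1}$$

We abbreviate $W_{\beta,m}(t)=(1+t)^me^{\beta t}$. This function is increasing and submultiplicative on $[0,\infty)$. The letter $C$ denotes a constant that may change from line to line.

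1.2. *Horospherical coordinates.* The map $(n,H,mK)\mapsto ne^Hm\,o$ identifies $N\times\mathfrak a_P\times D_P$ with $D$. By [6, Prop. 4.3], the three factors are orthogonal, and $\mathfrak a_P\times D_P$ carries the product metric. A left-invariant field $Y\in\mathfrak n$ has length proportional to $\|\mathrm{Ad}(e^Hm)^{-1}Y\|$.

Suppose that the $D_P$-coordinate stays in a compact set. The metric is then uniformly equivalent to one in which the root spaces are orthogonal and a fixed nonzero $e\in\Lambda^\bullet_\mu$ satisfies
$$|e|\asymp e^{\mu(H)}. \tag{2}$$

1.3. *The compactification* ([22, §4], [10]). The space $\overline X$ is obtained from the Borel–Serre compactification by collapsing the nilmanifolds $\Gamma_N\backslash N$ in its faces. It is compact and Hausdorff. It has one stratum $X_P$, a quotient of $D_P$, for each $\Gamma$-conjugacy class of rational parabolic subgroups.

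Suppose that $\Gamma$ is neat. A point $y\in X_P$ has a basis of neighbourhoods that meet $X$ in the sets
$$U=(\Gamma_N\backslash N)\times B,\qquad B=(H_0+\mathfrak a_P^+)\times O. \tag{3}$$
Here $H_0$ lies far inside $\mathfrak a_P^+$, and $O\subset D_P$ is a small ball centred at a lift of $y$.

Take $\chi_0\in C_c^\infty(O)$ equal to $1$ near the centre. Take a smooth $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. The function
$$\chi_0(z)\prod_{\alpha\in\Delta_P}\chi(\alpha(H-H_0))$$
extends continuously to $\overline X$, equals $1$ near $y$, and has bounded differential on $X$. So every open cover of $\overline X$ has a finite subordinate partition of unity whose members are smooth on $X$ and have bounded differentials. This observation is due to Zucker.

1.4. *Depth.* Put $\delta(x)=d(x,\Gamma o)$.

LEMMA 1.1. *On a set of the form (3), $\delta(n,H,z)=\|H\|+O(1)$.*

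*Proof.* We may take $n$ in a compact set, and this gives the upper bound.

For the lower bound, let $\mathbf Q\supset\mathbf P$ be a maximal rational parabolic subgroup. Let $v$ be a rational generator of the line $\Lambda^{\rm top}\mathfrak n_Q$ in $\Lambda^\bullet\mathfrak g$. For a $K$-invariant norm and $g=ne^Hmk$, we have
$$\|g^{-1}v\|=e^{-2\rho_Q(H)}\|v\|.$$
The orbit $\Gamma v$ lies in a lattice, so it is bounded away from zero. Hence the $\mathfrak a_P$-coordinate $H_\gamma$ of $\gamma o$ satisfies $\rho_Q(H_\gamma)\le C$ for all $\gamma\in\Gamma$.

The vectors dual to the forms $\rho_Q$ span the edges of the simplicial cone $\overline{\mathfrak a_P^+}$. Therefore $\langle H,H_\gamma\rangle\le C\|H\|$ for $H$ in that cone. Projection to $\mathfrak a_P$ is $1$-Lipschitz, so
$$d\big((n,H,z),\gamma o\big)\ge\|H-H_\gamma\|\ge\frac{\langle H,H-H_\gamma\rangle}{\|H\|}\ge\|H\|-C.\qquad\square$$

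1.5. *Differential forms.* Let $\Omega^\bullet$ denote the continuous forms whose distributional exterior derivative is continuous. By mollification, the usual rules for products, pullbacks and homotopies hold for these forms. In particular, they compute de Rham cohomology.

Let $\Omega^\bullet_\beta(X)$ be the complex of $\Gamma$-invariant $\omega\in\Omega^\bullet(D)$ such that, for some $C$ and $m$,
$$|\omega|+|d\omega|\le C\,W_{\beta,m}(\delta). \tag{4}$$
Define $\Omega^\bullet_\beta(U)$ for open $U\subset X$ by the same inequality. If $\Gamma'$ is normal of finite index in $\Gamma$, the two depth functions differ by a bounded amount. Hence
$$\Omega^\bullet_\beta(\Gamma\backslash D)=\Omega^\bullet_\beta(\Gamma'\backslash D)^{\Gamma/\Gamma'}. \tag{5}$$

Let $z$ be a point of a convex open subset of a Hadamard manifold. Geodesic contraction to $z$ gives an operator $\kappa_z$ of degree $-1$ with
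$$d\kappa_z+\kappa_zd=\mathrm{id}-\mathrm{ev}_z,\qquad |\kappa_z\omega|(x)\le C\,d(z,x)\sup_{[z,x]}|\omega|. \tag{6}$$
Here $\mathrm{ev}_z$ evaluates functions at $z$ and is zero in positive degrees. The estimate holds because each map of the contraction is $1$-Lipschitz.

## 2. Cocycles and differential forms

In this section $\Gamma$ may have torsion.

2.1. *A partition of unity.* A point $x$ deep in a cusp can have exponentially many orbit points at distance close to $\delta(x)$. Gaussian weights deal with this. Put $d_\gamma(x)=d(x,\gamma o)$ and
$$\varphi_\gamma=e^{-d_\gamma^2}\Big/\sum_{\gamma'\in\Gamma}e^{-d_{\gamma'}^2}.$$
There is an $a>0$ such that $\#\{\gamma:d_\gamma(x)\le t\}\le Ce^{at}$, uniformly in $x$. So the series and its first derivatives converge locally uniformly. The $\varphi_\gamma$ form an equivariant $C^1$ partition of unity on $D$.

LEMMA 2.1. *For all $\beta,m\ge0$,*
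$$\sum_\gamma(\varphi_\gamma+|d\varphi_\gamma|)\,W_{\beta,m}(d_\gamma)\le C\,W_{\beta,m+1}(\delta).$$

*Proof.* Write $W=W_{\beta,m}$. We first show that
$$\sum_\gamma\varphi_\gamma W(d_\gamma)\le C\,W(\delta). \tag{7}$$
The terms with $d_\gamma\le\delta+a$ contribute at most $W(\delta)W(a)$.

For an integer $j\ge0$, consider the terms with $\delta+a+j<d_\gamma\le\delta+a+j+1$. There are at most $Ce^{a(\delta+j)}$ of them. Each satisfies
$$\varphi_\gamma\le e^{\delta^2-d_\gamma^2}\le e^{-2a\delta-j^2}.$$
Their total contribution is at most $C\,W(\delta)\,e^{aj-j^2}W(a+j+1)$. This is summable in $j$, which proves (7).

Differentiating the definition of $\varphi_\gamma$ and applying (7) to $W_{0,1}$ gives
$$|d\varphi_\gamma|\le2\varphi_\gamma\Big(d_\gamma+\sum_{\gamma'}\varphi_{\gamma'}d_{\gamma'}\Big)\le C\varphi_\gamma(1+d_\gamma).$$
Now apply (7) with $m+1$ in place of $m$. $\square$

2.2. *The double complex.* For $\sigma=(\gamma_0,\dots,\gamma_p)$, put $F_\sigma=\max_id_{\gamma_i}$. This is a convex function on $D$, and $F_\sigma\ge\delta$. It attains its minimum $R(\sigma)$ at a unique point $z_\sigma$, the circumcentre.

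Let $T^{p,q}_\beta$ be the space of $\Gamma$-equivariant maps $\sigma\mapsto c_\sigma$ from $\Gamma^{p+1}$ to $\Omega^q(D)$ such that
$$|c_\sigma|+|dc_\sigma|\le C\,W_{\beta,m}(F_\sigma)$$
for some $C,m$ independent of $\sigma$. Deleting a vertex does not increase $F_\sigma$. So the simplicial coboundary $\partial$ and the exterior derivative make $T_\beta^{\bullet,\bullet}$ a double complex. It has augmentations
$$C^p_\beta(\Gamma)\to T_\beta^{p,0},\qquad \Omega^q_\beta(X)\to T_\beta^{0,q}.$$

PROPOSITION 2.2. *Both augmentations are quasi-isomorphisms to the total complex. The resulting isomorphism*
$$H^*_\beta(\Gamma)\simeq H^*(\Omega^\bullet_\beta(X))$$
*is compatible with increasing $\beta$ and with $H^*(\Gamma)\simeq H^*(X)$. For $\beta=0$ it is multiplicative.*

*Proof.* Fix $p$, and put $(\kappa c)_\sigma=\kappa_{z_\sigma}c_\sigma$. This is equivariant. By convexity, $F_\sigma\le F_\sigma(x)$ on the segment $[z_\sigma,x]$. Also
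$$d(z_\sigma,x)\le R(\sigma)+F_\sigma(x)\le2F_\sigma(x).$$
By (6), $\kappa c$ and $d\kappa c$ satisfy the required bound with $m+1$ in place of $m$. So $T^{p,\bullet}_\beta$ is exact in positive degrees. A closed element of $T^{p,0}_\beta$ is a family of constants. Evaluation at $z_\sigma$ shows that it lies in $C^p_\beta(\Gamma)$.

Now fix $q$, and put
$$(sc)_\sigma=\sum_\gamma\varphi_\gamma\,c_{(\gamma,\sigma)}.$$
We allow $\sigma$ to be empty, with $F_\emptyset=\delta$. Since $F_{(\gamma,\sigma)}=\max(d_\gamma,F_\sigma)$, Lemma 2.1 gives
$$|(sc)_\sigma|+|d(sc)_\sigma|\le C\sum_\gamma(\varphi_\gamma+|d\varphi_\gamma|)\big(W_{\beta,m}(d_\gamma)+W_{\beta,m}(F_\sigma)\big)\le C\,W_{\beta,m+1}(F_\sigma).$$
The series converge locally uniformly, and $\partial s+s\partial=\mathrm{id}$. So $T^{\bullet,q}_\beta$ is a resolution of $\Omega^q_\beta(X)$. This proves the first assertion.

The complexes $T_\beta$ increase with $\beta$. They lie in the double complex without growth conditions, which defines the usual isomorphism $H^*(\Gamma)\simeq H^*(X)$. Finally, $T_0$ is closed under the cup-wedge product, and both augmentations preserve products. $\square$

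## 3. Quasi-isomorphism

In 3.1–3.4 we assume that $\Gamma$ is neat.

3.1. *The sheaves.* For open $V\subset\overline X$, let $\mathcal L^\bullet_\beta(V)$ consist of the forms in $\Omega^\bullet(V\cap X)$ that satisfy an estimate (4) near each point of $V$. Let $\mathcal L^\bullet_\infty(V)=\Omega^\bullet(V\cap X)$.

These complexes of sheaves are fine, by 1.3. Since $\overline X$ is compact, their global sections are $\Omega^\bullet_\beta(X)$ and $\Omega^\bullet(X)$. So their hypercohomology is $H^*_\beta(\Gamma)$ and $H^*(\Gamma)$, respectively.

The stalk of $\mathcal L^\bullet_\beta$ at $y\in X_P$ is the direct limit of $\Omega^\bullet_\beta(U)$ over the sets (3). Fix such a set $U=(\Gamma_N\backslash N)\times B$. By Lemma 1.1, we may replace $\delta$ by $\|H\|$ in (4).

3.2. *Reduction to invariant forms.* Write forms on $U$ in a frame made of left-invariant forms on $N$ and forms on $B$. Let $\Omega^\bullet_\beta(U)^N$ be the subcomplex of forms whose coefficients do not depend on $n$. The next result is the theorem of Nomizu and van Est [19], [21], with bounds.

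PROPOSITION 3.1. *The inclusion $\Omega^\bullet_\beta(U)^N\subset\Omega^\bullet_\beta(U)$ is a quasi-isomorphism.*

*Proof.* Choose connected rational normal subgroups
$$N=N_0\supset N_1\supset\dots\supset N_l=\{1\}$$
such that each $N_i/N_{i+1}$ is one-dimensional and central in $N/N_{i+1}$. Let $E_i$ average the coefficients of a form over $(\Gamma\cap N_i)\backslash N_i$. This operator commutes with right translations, and hence with $d$. It preserves (4), by (2).

We have $E_l=\mathrm{id}$ and $E_iE_j=E_{\min(i,j)}$. The image of $E_0$ is $\Omega^\bullet_\beta(U)^N$. It therefore suffices to contract the image of each projector $E_{i+1}-E_i$.

Choose $Y\in\mathrm{Lie}(N_i)$ such that $\exp Y$ generates the image of $\Gamma\cap N_i$ in $N_i/N_{i+1}$. Regard $Y$ as a left-invariant vector field. Let $f$ be a coefficient of a form in the image of $E_{i+1}-E_i$. Then $s\mapsto f(n\exp sY)$ has period $1$ and mean zero. On such functions, and on such distributions, differentiation along $Y$ has the two-sided inverse
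$$Jf(n)=\int_0^1s\,f(n\exp sY)\,ds.$$

The Lie derivative $L_Y=d\iota_Y+\iota_Yd$ is the sum of two commuting operators. One differentiates the coefficients along $Y$. The other is the nilpotent action $\theta$ of $Y$ on $\Lambda^\bullet\mathfrak n^*$. So on currents in the image of $E_{i+1}-E_i$, the operator $L_Y$ has the inverse
$$L_Y^{-1}=\sum_{j\ge0}(-\theta)^jJ^{j+1},$$
where the sum is finite. This inverse commutes with $d$. Consequently $h=\iota_YL_Y^{-1}$ satisfies $dh+hd=\mathrm{id}$.

It remains to check the growth. The operator $J$ preserves continuity, and it preserves any bound on a coefficient that is independent of $n$. Both $\theta$ and $\iota_Y$ map $\Lambda^\bullet_\mu$ into $\sum_\alpha\Lambda^\bullet_{\mu-\alpha}$, where $\alpha$ runs over the roots in $\mathfrak n$. Since $\alpha(H)>0$ on $B$, they are uniformly bounded on $U$ by (2). Thus $h\omega$ is continuous and has the required growth. The same holds for $dh\omega=\omega-h\,d\omega$. $\square$

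3.3. *Integration along the chamber.* For each weight $\mu$, put
$$\psi_\mu(H)=\beta\|H\|-\mu(H).$$
Let $\mathcal A^\bullet_\mu$ be the complex of $\eta\in\Omega^\bullet(B)$ such that, for some $C$ and $m$,
$$|\eta|+|d\eta|\le C(1+\|H\|)^me^{\psi_\mu(H)}.$$
The differential of $\Lambda^\bullet\mathfrak n^*$ preserves weights. So (2) gives an isomorphism of complexes
$$\Omega^\bullet_\beta(U)^N=\bigoplus_\mu\Lambda^\bullet_\mu\otimes\mathcal A^\bullet_\mu. \tag{8}$$

LEMMA 3.2. *If $\|\mu\|_P\le\beta$, the inclusion of the constants in $\mathcal A^\bullet_\mu$ is a quasi-isomorphism. If $\|\mu\|_P>\beta$, the complex $\mathcal A^\bullet_\mu$ is acyclic.*

*Proof.* The function $\psi=\psi_\mu$ is convex and positively homogeneous.

In the first case, $\psi\ge0$ on the chamber, so the constants belong to $\mathcal A^\bullet_\mu$. The set $B$ is convex in the Hadamard manifold $\mathfrak a_P\times D_P$. Fix $b_1=(H_1,z_1)\in B$. On the segment from $b_1$ to $(H,z)$, the function $\psi$ is at most $\psi(H_1)+\psi(H)$. The segment has length at most $C(1+\|H\|)$. By (6), $\kappa_{b_1}$ preserves $\mathcal A^\bullet_\mu$ and contracts it to the constants.

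In the second case, there is a vector $v\in\overline{\mathfrak a_P^+}$ with $\psi(v)=-\varepsilon<0$. For $s\ge0$, the translation $\tau_s(H,z)=(H+sv,z)$ maps $B$ isometrically into itself, and
$$\psi(H+sv)\le\psi(H)-\varepsilon s.$$
Hence the integral
$$I\eta=-\int_0^\infty\iota_v\tau_s^*\eta\,ds$$
converges locally uniformly and satisfies the same type of bound as $\eta$. Moreover $\tau_s^*\eta\to0$ locally uniformly. The homotopy formula gives $dI+Id=\mathrm{id}$. $\square$

3.4. *Stalk cohomology.*

PROPOSITION 3.3. *For $y\in X_P$ and $0\le\beta\le\infty$, the inclusion of left-invariant forms induces an isomorphism*
$$H^*(\mathfrak n_P)_{\le\beta}\simeq H^*\big((\mathcal L^\bullet_\beta)_y\big).$$
*These isomorphisms are compatible with increasing $\beta$.*

*Proof.* For finite $\beta$, Proposition 3.1, (8) and Lemma 3.2 show that
$$\bigoplus_{\|\mu\|_P\le\beta}\Lambda^\bullet_\mu\longrightarrow\Omega^\bullet_\beta(U)$$
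is a quasi-isomorphism. This map is compatible with shrinking $U$, so we may pass to the limit. For $\beta=\infty$, use Nomizu's theorem and the contractibility of $B$. $\square$

3.5. *Proof of Theorems A and B.* Suppose first that $\Gamma$ is neat. Theorem B(i) follows from 3.1 and Proposition 3.3.

By (1), the inclusion $\mathbb C_{\overline X}\to\mathcal L^\bullet_0$ is a quasi-isomorphism of sheaves of differential graded algebras. Its composite with $\mathcal L^\bullet_0\to\mathcal L^\bullet_\infty$ induces restriction to $X$. Therefore
$$H^*_0(\Gamma)\simeq H^*(\overline X), \tag{9}$$
compatibly with products and with the maps to $H^*(\Gamma)$.

Next let $0\le\beta<\beta'\le\infty$, and suppose that $\Sigma_k$ does not meet $(\beta,\beta']$. By Proposition 3.3, the map $\mathcal L^\bullet_\beta\to\mathcal L^\bullet_{\beta'}$ is injective on all stalk cohomology and bijective in degrees at most $k$. Its cone thus has no cohomology sheaves in degrees at most $k$. It follows that
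$$H^k_\beta(\Gamma)\xrightarrow{\ \sim\ }H^k_{\beta'}(\Gamma), \tag{10}$$
where $H^k_\infty(\Gamma)$ means $H^k(\Gamma)$.

For general $\Gamma$, choose a neat normal subgroup $\Gamma'$ of finite index. The space $\overline X$ is the quotient of the compactification of $\Gamma'\backslash D$ by $\Gamma/\Gamma'$. Taking invariants, and using (5) and Proposition 2.2, proves (9) and (10) for $\Gamma$.

By (10), the image of $H^k_\beta(\Gamma)$ in $H^k(\Gamma)$ depends only on the largest element of $\Sigma_k$ not exceeding $\beta$. Such an element exists because $0\in\Sigma_k$. The image is all of $H^k(\Gamma)$ for $\beta=\max\Sigma_k$, and $\max\Sigma_k\le2\|\rho_0\|$ by (1). This proves Theorem B(ii). By (5), restriction to a subgroup of finite index does not change $\beta(\xi)$.

Finally, assume the hypotheses of Theorem A. Then $\Gamma$ is an irreducible lattice of higher rank. By the theorem of Lubotzky, Mozes and Raghunathan [16], its word metric is quasi-isometric to $d(\gamma o,\gamma'o)$. The radius $R(\sigma)$ lies between half the diameter of $\{\gamma_io\}$ and that diameter. So $C^\bullet_0(\Gamma)$ is exactly the complex of polynomial cochains, and (9) is Theorem A. $\square$

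3.6. *Proof of Corollary A.* Clearly (2) implies (1). A subexponential cocycle belongs to $C^k_\beta(\Gamma)$ for every $\beta>0$. Theorem B(ii) then gives $\beta(\xi)=0$. So (1) implies (4), by (9).

For (4)$\Rightarrow$(3), we may assume by averaging that $\Gamma$ is neat. The smooth forms $\omega$ with $\omega$ and $d\omega$ locally bounded on $\overline X$ make up a complex of fine sheaves. The map $\mathbb C_{\overline X}\to\mathcal L^\bullet_\infty$ factors through this complex. Hence a class extending to $\overline X$ is represented by one of its closed global sections, which is a bounded form.

For (3)$\Rightarrow$(2), we use a standard fact: a bounded closed $j$-form $\omega$ on $D$ with $j>r$ has a primitive bounded by $C\sup|\omega|$. To see this, use real Iwasawa coordinates $(n,H)$, and let $\tau_s$ translate $H$ by $sv$ with $v$ regular and dominant. This flow is isometric in $r$ directions and contracts the orthogonal directions exponentially. Thus $|\tau_s^*\omega|\le Ce^{-\varepsilon s}\sup|\omega|$, and $-\int_0^\infty\iota_v\tau_s^*\omega\,ds$ is the desired primitive.

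Now let $\omega$ be a bounded closed form representing $\xi$, viewed in $T_0^{0,k}$. Take a $d$-primitive and apply $\partial$. After $k$ repetitions we obtain a group cocycle representing $\pm\xi$.

While the form degree exceeds $r$, use the bounded primitives just constructed. They can be chosen equivariantly, since $\Gamma$ acts freely on $\Gamma^{p+1}$. In each of the remaining $\min(k,r)$ steps use $\kappa$, which costs one factor $1+F_\sigma$. Evaluation at $z_\sigma$ bounds the resulting cocycle by $C(1+R(\sigma))^{\min(k,r)}$. $\square$

## 4. Classes of exponential growth

We obtain lower bounds for exponents from cycles that shrink in the cusps. To show that these cycles are nonzero, we intersect them with modular symbols, a method due to Ash and to Ash and Borel [1], [2].

4.1. *Shrinking cycles.* Let $\Gamma$ be neat and $\mathbf P$ proper. Let $Z\subset\Gamma_P\backslash(N\times D_P)$ be a closed oriented manifold which is the preimage of a submanifold of $X_P$. Placing $Z$ at height $H\in\mathfrak a_P$ gives a cycle $Z(H)$ in $X$. Its homology class does not depend on $H$.

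LEMMA 4.1. *If $\xi$ is nonzero on $Z(H)$, then $\beta(\xi)\ge2\|\rho_P\|$.*

*Proof.* By 1.2, the cycle $Z(H)$ has volume $Ce^{-2\rho_P(H)}$. On it, $\delta\le\|H\|+C$. Let $H$ tend to infinity along the ray dual to $\rho_P$. If $\omega\in\Omega^\bullet_\beta(X)$ represents $\xi$, then
$$\Big|\int_{Z(H)}\omega\Big|\le C(1+\|H\|)^me^{(\beta-2\|\rho_P\|)\|H\|}.$$
The left side is a nonzero constant, so $\beta\ge2\|\rho_P\|$. $\square$

4.2. *Proof of Theorem* C(i). Let $\mathbf P$ be minimal and let $\mathbf S\subset\mathbf P$ be a maximal $\mathbb Q$-split torus. Let $\mathbf P=\mathbf P_1,\dots,\mathbf P_t$ be the minimal rational parabolic subgroups containing $\mathbf S$.

Each $\mathbf P_i$ is the stabilizer of the rational line $\Lambda^{\rm top}\mathfrak n_{P_i}$. Choose primitive generators of these lines in a $\Gamma$-stable lattice. Modulo a large integer, they are pairwise distinct even up to sign. So after passing to a subgroup of finite index, we may assume that no $\mathbf P_i$ with $i>1$ is $\Gamma$-conjugate to $\mathbf P$. We may also assume that $\Gamma$ is neat and preserves the orientation of $D$.

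Choose $n_0\in N$ with $\mathbf S(\mathbb R)^0=n_0A_Pn_0^{-1}$, and let
$$\Phi=\mathbf S(\mathbb R)^0\,n_0o=\{n_0\}\times\mathfrak a_P\times\{z_0\}.$$
This flat is the union of $t$ closed chambers. The $i$-th chamber lies in a Siegel set for $\mathbf P_i$. Hence $\Phi\to X$ is proper and defines a locally finite cycle.

The manifold $Z=\Gamma_P\backslash(N\times D_P)$ is compact, since $\mathbf P$ is minimal. It is orientable, since its normal bundle is trivial. Its dimension is complementary to that of $\Phi$.

We use the following consequence of reduction theory [5, 12.6, 15.4]. If $\alpha(H)$ is large enough for every $\alpha\in\Delta_P$, then a translate $\gamma(N\times\{H\}\times D_P)$ can meet a fixed Siegel set for $\mathbf P_i$ only when $\gamma\mathbf P\gamma^{-1}=\mathbf P_i$.

By our choice of $\Gamma$, this forces $i=1$ and $\gamma\in\Gamma_P$. So $\Phi$ meets $Z(H)$ only at $(n_0,H,z_0)$, and the intersection is transverse. Therefore $Z(H)$ is nonzero in homology. Any class that is nonzero on it has exponent $2\|\rho_0\|$, by Lemma 4.1 and Theorem B(ii). $\square$

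4.3. *Proof of Theorem* C(ii). By Kostant's theorem, the weights of $H^q(\mathfrak n_P)$ are restrictions of $w\rho_0-\rho_0$, where $w$ is a permutation of length $\ell(w)=q$. We claim that
$$\|\rho_0-w\rho_0\|^2=\sum_i(w(i)-i)^2\le\ell(w)(\ell(w)+1).$$
Suppose that $w(i)<w(i+1)$. Interchanging these two entries raises the length by one and raises the sum by $2(w(i+1)-w(i))$. Each value strictly between $w(i)$ and $w(i+1)$ forms an inversion with one of them. So $w(i+1)-w(i)\le\ell(w)+1$, and the claim follows by induction. Theorem B(ii) now gives the upper bound $\sqrt{k(k+1)}$.

To construct the extremal class, identify $D$ with the positive definite forms $q$ of determinant one on $\mathbb R^n$. Consider pairs $(L,v)$ with $\mathbb Z^n=L\oplus\mathbb Zv$. The map
$$D\to L_{\mathbb R}^*,\qquad q\mapsto q(\cdot,v)|_L,$$
is transverse to zero. Its zero set $D_{L,v}$ has codimension $n-1$.

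Orient $L$ so that a positive basis of $L$, followed by $v$, is a positive basis of $\mathbb Z^n$. This co-orients $D_{L,v}$. Replacing $v$ by $-v$ multiplies the co-orientation by $(-1)^n$.

- If $n$ is even, take all pairs, identify $(L,v)$ with $(L,-v)$, and let $\Gamma=\mathrm{SL}(n,\mathbb Z)$.
- If $n$ is odd, take the pairs with $v\equiv e_n\pmod3$, and let $\Gamma$ be the principal congruence subgroup of level $3$.

In both cases we have a $\Gamma$-invariant family of co-oriented submanifolds. The family is locally finite. Indeed, for $q\in D_{L,v}$, the projection onto $\mathbb Zv$ along $L$ is an integral matrix of $q$-operator norm one, and only finitely many such matrices occur as $q$ ranges over a compact set.

Let $\Gamma'$ be a neat normal subgroup of finite index. The Poincaré dual of the family in $\Gamma'\backslash D$ is invariant under $\Gamma/\Gamma'$. It thus defines a class $\xi\in H^{n-1}(\Gamma)$.

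Put $L_0=\mathbb Ze_1+\dots+\mathbb Ze_{n-1}$, and let $\mathbf P$ be the stabilizer of its span. Let $q_0$ be a multiple of the $A_{n-1}$ form on $L_0$; this lattice is orthogonally indecomposable. Consider the $N$-orbit
$$q_u(y+te_n)=q_0(y-tu)+Tt^2,\qquad u\in L_0\otimes\mathbb R.$$
Here $T>\max_{i<n}q_0(e_i)$, and the forms are scaled to have determinant one.

Suppose that $q_u\in D_{L,v}$. For $i<n$, the two orthogonal components of $e_i$ have $q_u$-value less than $T$. They therefore lie in $L_0$, so
$$L_0=(L_0\cap L)\oplus(L_0\cap\mathbb Zv).$$
Since $L_0$ is indecomposable of rank at least two, we get $L=L_0$. Then $v=\pm(e_n+u')$ with $u'\in L_0$, and
$$q_u(y,v)=\pm q_0(y,u'-u)\qquad(y\in L_0).$$
So $u=u'$, and the intersection is transverse.

The intersection points form a single $\Gamma_N$-orbit, and all have the same sign. Thus $\xi$ is nonzero on the torus $\Gamma'_N\backslash N$. Lemma 4.1 gives
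$$\beta(\xi)\ge\|2\rho_P\|=\|(1,\dots,1,1-n)\|=\sqrt{n(n-1)}.$$
This equals the upper bound for $k=n-1$. $\square$

## 5. Complements

In 5.1–5.3 we keep the hypotheses of Theorem A.

5.1. *The kernel of the comparison map.* The boundary of $\overline X$ has codimension at least two. If $\Gamma$ preserves orientation and $d=\dim D$, it follows that
$$H^d_{\rm pol}(\Gamma)\simeq H^d_c(X)\simeq\mathbb C,$$
whereas $H^d(\Gamma)=0$. So the comparison map is not injective. By Theorem C(i), it is also not surjective on any sufficiently small subgroup of finite index. By Theorem C(ii), it is not surjective for $\mathrm{SL}(n,\mathbb Z)$ itself when $n\ge4$ is even.

5.2. *Interior and square-integrable classes.* Compactly supported forms are bounded, and bounded forms on $X$ are square-integrable. By Corollary A, every class in the image of $H^*_c(X)$ has a polynomial cocycle. Conversely, a class with no square-integrable representative has no subexponential cocycle.

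5.3. *Weighted $\ell^1$-seminorms.* Give a bar chain $\sum a_\sigma\sigma$ the norm $\sum|a_\sigma|(1+\operatorname{diam}\sigma)^m$, using the word metric. This induces a seminorm on $H_k(\Gamma)$. By the Hahn–Banach theorem, the seminorm is positive on a class exactly when some polynomial cocycle of degree at most $m$ is nonzero on that class. By Corollary A, for every $m\ge\min(k,r)$ its null space is
$$\ker\big(H_k(X)\to H_k(\overline X)\big).$$

5.4. *The rank hypothesis.* Irreducibility and higher rank were used only to compare the word metric with the metric of $D$. Theorems B and C(i), and the isomorphism (9), hold for every $\Gamma$ in the introduction, with growth measured in $D$. In rank one the two metrics are not comparable. There the answer for the word metric is $H^*(\Gamma)$ [12], while the answer for the metric of $D$ is $H^*(\overline X)$. For the compactification itself and its other descriptions, see [7].
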